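\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\mathbb R^d\setminus\{0\}}
\DeclareMathOperator{\dv}{div}

\title[Isolated singularities for the $p$-Laplacian]{Symmetry and isolated singularities for the critical $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the isolated singularities of positive solutions of
\[
 -\Delta_pu=|x|^{-s}u^{q-1}
\]
for $1<p<d$, $0\le s<p$, and every $q$ above the Serrin exponent, up to and
including the critical exponent $p(d-s)/(d-p)$. In the critical case a
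singularity is either removable, or $u=U(|x|)(1+O(|x|))$ for a Fowler solution
$U$, and the Fowler solutions are the only singular solutions in $\Rp$. In the
subcritical case a singular solution is asymptotic to an explicit power of
$|x|$. No energy, growth or symmetry assumption is made. This extends the
theorems of Gidas and Spruck (1981) and of Caffarelli, Gidas, and Spruck (1989)
from $p=2$ to all $1<p<d$.

The proof uses no Kelvin transform. Symmetry comes from a $p$-independent
continuous rearrangement that fixes a neighborhood of the singularity and has
bounded speed at infinity.
\end{abstract}

\maketitle

\section{Introduction and main results}

The optimizers of a sharp Sobolev inequality are a small part of the solution
set of its Euler--Lagrange equation. A dilation-invariant equation also has
solutions of infinite energy that blow up at a point at the invariant rate.
They are the local models for isolated singularities, and the main question
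about them is whether they are radial. For the Laplacian this was answered by
Gidas and Spruck \cite{GS81} in the subcritical case and by Caffarelli, Gidas,
and Spruck \cite{CGS89} in the critical case.

We study the question for $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$ and the
equation
\begin{equation}\label{eq:main}
 -\Delta_pu=|x|^{-s}u^{q-1},\qquad u>0,
\end{equation}
in the range
\begin{equation}\label{eq:range}
 \begin{gathered}
 d\ge2,\qquad 1<p<d,\qquad 0\le s<p,\\
 q_S:=1+\frac{(p-1)(d-s)}{d-p}<q\le q_c:=\frac{p(d-s)}{d-p}.
 \end{gathered}
\end{equation}
For $q=q_c$ and $s=bq$, this is the Euler--Lagrange equation of the
Caffarelli--Kohn--Nirenberg (CKN) inequality
$\||x|^{-b}u\|_q\le C\||x|^{-a}\nabla u\|_p$ \cite{CKN84} with $a=0$ and
$0\le b<1$. For $s=0$ one has $q_c=p^*:=dp/(d-p)$. By a \emph{solution} in an
open set we mean a positive weak solution in
$W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$. Nothing is assumed at a deleted
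point. Put
\begin{equation}\label{eq:exponents}
 \beta=\frac{p-s}{q-p},\qquad a_c=\frac{d-p}{p},\qquad
 \gamma=\frac{d-p}{p-1},\qquad \hat\beta=(p-1)(\gamma-\beta).
\end{equation}
The condition on $q$ in \eqref{eq:range} says $a_c\le\beta<\gamma$, with
$\beta=a_c$ exactly when $q=q_c$. The function $|x|^{-\gamma}$ is $p$-harmonic
in $\Rp$, and \eqref{eq:main} has the solution
\[
 w_0|x|^{-\beta},\qquad w_0:=(\hat\beta\beta^{p-1})^{1/(q-p)}.
\]
For $q=q_c$, a \emph{Fowler solution} is a radial solution $U$ in $\Rp$ such
that $r^{\beta}U(r)$ is a periodic, possibly constant, function of $\log r$. Up
to dilations these form a one-parameter family (Lemma~\ref{lem:ode}).

\subsection{Background and regular solutions}

The symmetry threshold for CKN optimizers was found by Dolbeault, Esteban, and
Loss \cite{DEL16} for $p=2$. Fan, Li, and Zhang \cite{FLZ26} recently found it
for all $p$, replacing tools special to $p=2$ by a rearrangement argument that
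does not depend on $p$. Their work is the starting point of this paper. Their
argument compares energies and so applies to minimizers. The solutions studied
here have infinite energy.

Consider $s=0$ and $q=p^*$. Entire solutions of finite energy were classified
in \cite{DMMS14,V16,Sc16}. The energy assumption was removed in certain ranges
of $p$ and $d$ in \cite{CMR23,Ou25}, and for all $1<p<d$ by Y.~R.-Y. Zhang
\cite{Z26}. Le \cite{Le26} extended this to anisotropic operators. Thus every
solution in $\R^d$ is a translate and dilate of the Aubin--Talenti function
\begin{equation}\label{eq:bubble}
 U_\star(x)=c_{d,p}\bigl(1+|x|^{p/(p-1)}\bigr)^{-(d-p)/p}.
\end{equation}

For $p=2$, singular solutions are described in \cite{GS81,CGS89}; see
\cite{KMPS99} for refined asymptotics and \cite{BVV91,HLW11} for weights. For
$p\ne2$, the range $q<q_S$ is governed by the theory of Serrin \cite{S64,S65};
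see also \cite{GV88,BV89}. For $q>q_S$, radial solutions were analyzed by
Guedda and V\'eron \cite{GV88} and Bidaut-V\'eron \cite{BV89}. Serrin and Zou
\cite{SZ02} proved the bound $u\le C|x|^{-\beta}$ for $s=0$ and $q<p^*$. Moving
planes give symmetry of singular solutions of Dirichlet problems in bounded
symmetric convex domains \cite{EMS19}. To our knowledge, for $p\ne2$ neither
asymptotic symmetry at an isolated singularity nor symmetry in $\Rp$ was known
in the range \eqref{eq:range}.

The obstruction is the lack of a Kelvin transform. For $p=2$ it gives a
singular solution the fast decay that is needed to start moving planes. It also
underlies the proofs of the upper bound at the critical exponent in
\cite{CGS89,KMPS99}.

\subsection{Main results}

We call the singularity \emph{removable} if $u$ extends to a continuous weak
solution across the origin. Write $B_r=\{|x|<r\}$.

\begin{theorem}[Isolated singularities]\label{thm:local}
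Assume \eqref{eq:range}, and let $u$ solve \eqref{eq:main} in
$B_1\setminus\{0\}$ with a nonremovable singularity.
\begin{enumerate}[(i)]
\item If $q=q_c$, there is a Fowler solution $U$ such that
\[
 u(x)=U(|x|)\bigl(1+O(|x|)\bigr)\qquad\text{as }x\to0 .
\]
\item If $q<q_c$, then $|x|^\beta u(x)\to w_0$ as $x\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Global singular solutions]\label{thm:global}
Assume \eqref{eq:range}, and let $u$ solve \eqref{eq:main} in $\Rp$ with a
nonremovable singularity. Then $u$ is radial and strictly decreasing. If
$q=q_c$, then $u$ is a Fowler solution.
\end{theorem}

Both theorems rest on the following symmetry result. It allows slow decay and
an arbitrary rate of blow-up, and the nonlinearity need not be Lipschitz.

\begin{theorem}\label{thm:sym}
Let $1<p<d$, and let $f:(0,\infty)^2\to[0,\infty)$ be continuous and
nonincreasing in its first variable. Let $u\in C^1(\Rp)$ be a positive weak
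solution of $-\Delta_pu=f(|x|,u)$ in $\Rp$, with $u(x)\to\infty$ as $x\to0$.
Suppose that
\begin{equation}\label{eq:decay}
 u\le C|x|^{-\beta},\qquad f(|x|,u)\le C|x|^{-p}u^{p-1}\qquad(|x|\ge1)
\end{equation}
for some $\beta>0$ with $p(\beta+1)>d-1$. Then $u$ is radial and $u'<0$.
\end{theorem}

For equations with a Hardy potential, symmetry has been proved for solutions of
finite energy; see \cite{OSV20}. When $q<p^*$, Theorem~\ref{thm:sym} applies to
all solutions.

\begin{corollary}\label{cor:hardy}
Let $1<p<d$, $0\le s<p$, $p<q\le q_c$, $q<p^*$, and $\lambda>0$. Every solution
in $\Rp$ of
\begin{equation}\label{eq:hardy}
 -\Delta_pu=\lambda|x|^{-p}u^{p-1}+|x|^{-s}u^{q-1}
\end{equation}
is radial.
\end{corollary}

\begin{remark}
For $p=2$ and $s=0$, the error $O(|x|)$ in Theorem~\ref{thm:local} is attained
by conformal deformations of Fowler solutions \cite{KMPS99}. For $p=2$ and
$d\ge4$, Theorem~\ref{thm:sym} fails when $p(\beta+1)=d-1$: take
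$u=|x|^{-\beta}\psi(x/|x|)$, where $\psi$ is a nonconstant solution of the
Yamabe equation on $\mathbb S^{d-1}$. Our rearrangement uses translation
invariance of the gradient term. It does not cover the CKN equation with
$a\ne0$.
\end{remark}

\subsection{Outline of the proof}

\begin{enumerate}[(1)]
\item \emph{Symmetry (Section~\ref{sec:sym}).}
On each line parallel to a fixed direction we slide the components of the
superlevel sets, a midpoint $\zeta$ having velocity $-\varphi(\zeta)$. Sliding
intervals goes back to Rogers \cite{R57} and to Brascamp, Lieb, and Luttinger
\cite{BLL74}. Its use for critical points, with $\varphi(\zeta)=\zeta$, is due
to Brock \cite{B95,B00}, and a version with unit speed appears in
\cite{CHVY19}. For $q=q_c$, the first choice leaves an error of order one at
both ends, and the second leaves an unbounded error at the origin. We take
$\varphi$ bounded and zero near $0$. Then there is no error at the singularity,
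and the error at radius $R$ is $O(R^{d-1-p(\beta+1)})$.

\item \emph{Two-sided bounds (Section~\ref{sec:bounds}).}
We show that $u$ is comparable to $|x|^{-\beta}$ at a nonremovable singularity.
For $q=p^*$ we must exclude bubbles that approach the origin. We follow the
Pohozaev approach to blow-up developed by Schoen; see \cite{Li95,KMPS99}, and
\cite{Z26} for a related Harnack inequality for the $p$-Laplacian. A
$p$-harmonic limit with a pole must be a multiple of the fundamental solution
(Lemma~\ref{lem:mass}), and this rules out both clusters and necks.

\item \emph{The tangent solution (Section~\ref{sec:proofs}).}
By the first two steps, all limits of rescalings are radial. Barriers built from
the translation Jacobi field show that the nonradial part of $u$ has relative
size $O(|x|)$. This selects a single Fowler solution.
\end{enumerate}

\section{Scaling and radial solutions}

\subsection{Compactness and the Pohozaev integral}

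Equations \eqref{eq:main} and \eqref{eq:hardy} are invariant under
$u\mapsto u_r$, where $u_r(x):=r^\beta u(rx)$. We write
\[
 M(r)=\min_{|x|=r}u,\qquad N(r)=\max_{|x|=r}u,\qquad m(r)=r^\beta M(r).
\]
If $u$ is a positive supersolution in a punctured ball, comparison with
$M(r)-\varepsilon|x|^{-\gamma}$ gives $u\ge M(r)$ in $B_r\setminus\{0\}$. So
$M$ is nonincreasing.

If $0\le-\Delta_pu\le Ku^{p-1}$ in a domain $D$, the Harnack inequality
\cite{S64} and the estimates of \cite{DB83,T84} give
$\|u\|_{C^{1,\alpha}(D')}\le C\min_{D'}u$ for every compact $D'\subset D$. In
particular, if $0\le-\Delta_pu\le K|x|^{-p}u^{p-1}$ for $r/2<|x|<2r$, then
\begin{equation}\label{eq:harnack}
 N(r)+r\max_{|x|=r}|\nabla u|\le CM(r).
\end{equation}
Also, a locally bounded sequence $u_j$ of solutions in a domain has a
subsequence with one of two behaviors. Either $u_j$ converges in $C^1_{\rm loc}$
to a solution, or there are $\varepsilon_j\to0$ such that $u_j/\varepsilon_j$
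converges in $C^1_{\rm loc}$ to a positive $p$-harmonic function.

With $\nu$ the outer normal, define
\begin{align*}
 P_0(u;z,r)&=\int_{|x-z|=r}\Bigl(r|\nabla u|^{p-2}u_\nu^2-\frac rp|\nabla u|^p
      +a_c\,u|\nabla u|^{p-2}u_\nu\Bigr),\\
 P(u;z,r)&=P_0(u;z,r)+\frac{r^{1-s}}q\int_{|x-z|=r}u^q,
\end{align*}
where $z=0$ if $s>0$. The Pohozaev identity holds for $C^1$ weak solutions
\cite{DMS03}. On an annulus where $u$ solves \eqref{eq:main} it reads
\begin{equation}\label{eq:poh}
 P(u;z,R)-P(u;z,r)=\Bigl(\frac{d-s}q-a_c\Bigr)\int_{r<|x-z|<R}|x|^{-s}u^q\,dx .
\end{equation}
The coefficient is positive for $q<q_c$ and zero for $q=q_c$. In the latter case
$P(u):=P(u;0,r)$ is independent of $r$, and $P(u_r)=P(u)$. If $s=0$, $q=p^*$,
and $u$ solves the equation in a neighborhood of the closed ball
$\{|x-z|\le r\}$, then $P(u;z,r)=0$. Since $q>p$, whenever $\varepsilon_j\to0$
and $u_j/\varepsilon_j\to G$ in $C^1$ near the sphere $|x-z|=r$,
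\begin{equation}\label{eq:pohlimit}
 \varepsilon_j^{-p}P(u_j;z,r)\to P_0(G;z,r).
\end{equation}

We use three further results.
\begin{enumerate}[(A)]
\item If $p<q<p^*$, the equation $-\Delta_pU=U^{q-1}$ has no positive solution
in $\R^d$ \cite{SZ02}.
\item Every positive solution of $-\Delta_pU=U^{p^*-1}$ in $\R^d$ has the form
$r^{a_c}U_\star(r(x-z))$ \cite{Z26,Le26}. This is needed only when $s=0$ and
$q=p^*$.
\item A positive $p$-harmonic function in a punctured neighborhood of $0$
either extends $p$-harmonically to $0$, or equals $B|x|^{-\gamma}+O(1)$ with
$B>0$ \cite{S64,KV86}.
\end{enumerate}

\subsection{The phase plane}

For a radial function $U$ with $U'<0$, put $t=\log r$, $w=r^\beta U$, and
$\xi=(-r^{\beta+1}U')^{p-1}$. Equation \eqref{eq:main} becomes
\begin{equation}\label{eq:ode}
 \dot w=\beta w-\xi^{1/(p-1)},\qquad \dot\xi=w^{q-1}-\hat\beta\xi .
\end{equation}
The only equilibrium in the open quadrant is $X_0=(w_0,(\beta w_0)^{p-1})$. The
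vector field has constant divergence $\beta-\hat\beta=p(\beta-a_c)$, and its
Jacobian determinant at $X_0$ is $\beta\hat\beta(q-p)/(p-1)>0$. For $q=q_c$ the
system is Hamiltonian, with
\[
 H(w,\xi)=\frac{p-1}p\,\xi^{p/(p-1)}-\beta w\xi+\frac{w^q}q,
 \qquad P(U)=|\mathbb S^{d-1}|\,H(w,\xi).
\]
The function $H$ is coercive on the closed quadrant and nonnegative on the
axes, and $E_0:=H(X_0)<0$. Hence $X_0$ is its unique minimum point. This minimum
is nondegenerate.

\begin{lemma}\label{lem:ode}
Let $U$ be a radial solution in $\Rp$ with $C^{-1}\le r^\beta U\le C$. If
$q<q_c$, then $U=w_0r^{-\beta}$. If $q=q_c$, then $U$ is a Fowler solution and
$P(U)<0$. Moreover, for $q=q_c$ and $E_0<E<0$, the set $\{H=E\}$ is a single
periodic orbit.
\end{lemma}

\begin{proof}
By \eqref{eq:harnack}, the flux $-r^{d-1}|U'|^{p-2}U'$ is $O(r^{\hat\beta})$. It
therefore equals $\int_0^r\rho^{d-1-s}U^{q-1}d\rho$, which is comparable to
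$r^{\hat\beta}$. So $U'<0$, and $(w,\xi)$ stays in a compact subset of the open
quadrant.

If $q<q_c$, then $X_0$ is a source, and Bendixson's criterion excludes periodic
orbits. By the Poincar\'e--Bendixson theorem the orbit is $X_0$.

If $q=q_c$, the orbit is either $X_0$ or a compact component of a regular level
set of $H$, hence periodic. At a minimum of $w$ on a periodic orbit we have
$\xi=(\beta w)^{p-1}$ and $\dot\xi\le0$. There $w\le w_0$ and
$H=w^q/q-(\beta w)^p/p$. This expression is negative and strictly decreasing on
$(0,w_0]$. So $H<0$, and the value of $H$ determines the orbit. Finally, for
$E_0<E<0$ the set $\{H=E\}$ is nonempty, compact, and regular, so it consists
of periodic orbits.
\end{proof}

\section{Radial symmetry by sliding superlevel sets}\label{sec:sym}

In this section $u$, $f$, and $\beta$ are as in Theorem~\ref{thm:sym}. We set
$u(0)=+\infty$. Fix a direction and write $x=(y,x')\in\R\times\R^{d-1}$.

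\subsection{The flow}

Fix $\delta>0$. Let $\varphi$ be a smooth odd function with $|\varphi|\le1$,
$\varphi=0$ on $[-\delta,\delta]$, and $\varphi'>0$ outside $[-\delta,\delta]$.
Let $\Phi_t$ be the flow of $\dot\zeta=-\varphi(\zeta)$.

Let $A\subset\R$ be a finite union of bounded open intervals with disjoint
closures. Translate each interval so that its midpoint follows $\Phi_t$. When
intervals touch, merge them and continue with the new midpoint. There are
finitely many mergers. Call the resulting set $S_tA$, so that $|S_tA|=|A|$.

\begin{lemma}\label{lem:slide}
Let $\kappa\ge0$ be bounded, even, and nonincreasing on $[0,\infty)$. For any
two such sets $A$ and $B$, the integrals
\[
 \int_{S_tA}\kappa(y)\,dy,\qquad
 \int_{S_tA}\int_{S_tB}\kappa(y-y_1)\,dy_1\,dy
\]
are nondecreasing in $t$. Moreover $|S_tA\cap S_tB|\ge|A\cap B|$.
\end{lemma}

\begin{proof}
Both integrals are continuous in $t$. Between mergers, the second is a sum over
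pairs of intervals. A convolution of symmetric decreasing functions is
symmetric decreasing, so each term is a nonincreasing function of the distance
between the two midpoints. That distance does not increase, since $\varphi$ is
nondecreasing. For the first integral, use in the same way that each midpoint
moves toward $0$ or stays fixed. The last assertion follows by letting $\kappa$
tend to a Dirac mass.
\end{proof}

Thus $S_t$ preserves inclusions and does not increase the measure of a
symmetric difference.

For $c>0$ put $A(c,x')=\{y:u(y,x')>c\}$. Let $\mathcal R$ be the set of pairs
$(c,x')$ such that $c$ is a regular value of $u(\cdot,x')$. The map
$u:\Rp\to(0,\infty)$ is proper, so $\mathcal R$ is open. By the one-dimensional
Sard theorem, for each $x'$ it contains $(c,x')$ for almost every $c$. On
$\mathcal R$, the set $A(c,x')$ is a finite union of intervals with disjoint
closures, and their endpoints are locally $C^1$ functions of $(c,x')$. Hence
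$(c,x')\mapsto\mathbf 1_{S_tA(c,x')}$ is continuous from $\mathcal R$ to
$L^1(\R)$. Define the measurable function
\[
 u^t(y,x')=\int_0^\infty\mathbf 1_{S_tA(c,x')}(y)\,dc .
\]
By nestedness, $\{u^t(\cdot,x')>c\}$ is the union of the sets $S_tA(c_1,x')$
over regular values $c_1>c$. By monotone convergence, preservation of measure
and the inequalities of Lemma~\ref{lem:slide} pass to the superlevel sets of
$u$ and $u^t$ at all positive levels.

Endpoints move with speed at most one, so
\begin{equation}\label{eq:speed}
 \min_{|\tau|\le t}u(y+\tau,x')\le u^t(y,x')\le\max_{|\tau|\le t}u(y+\tau,x').
\end{equation}
Choose $c_*$ such that $\{u>c_*\}\subset B_\delta$. At levels above $c_*$ no
interval moves. Therefore
\begin{equation}\label{eq:frozen}
 (u^t-c_*)_+=(u-c_*)_+ ,
\end{equation}
and $u^t=u$ in a neighborhood of the origin that does not depend on $t$.

\subsection{Decrease of the energy}

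\begin{lemma}\label{lem:ps}
We have $u^t\in W^{1,p}_{\rm loc}(\Rp)$. The measures
\[
 \mathcal E^t(\Omega):=\int_{\{(u^t(x),x')\in\Omega\}}|\nabla u^t|^p\,dx,
 \qquad \Omega\subset(0,\infty)\times\R^{d-1},
\]
satisfy $\mathcal E^t\le\mathcal E^0$.
\end{lemma}

\begin{proof}
For $0<c_1<c_2$ let $T(c)=\min\{(c-c_1)_+,c_2-c_1\}$, $v=T(u)$, and
$v^t=T(u^t)$. The function $v$ is Lipschitz with compact support. For a Borel
set $V\subset\R^{d-1}$ put
\[
 I_\varepsilon(v)=\iint_{|x-z|<\varepsilon,\ x'\in V}|v(x)-v(z)|^p\,dx\,dz .
\]
For $a,b\ge0$ and $p>1$,
\[
 |a-b|^p=a^p+b^p-p(p-1)\int_0^a\!\!\int_0^b|\sigma-\tau|^{p-2}\,d\sigma\,d\tau .
\]
Insert this identity in $I_\varepsilon$. The first two terms do not change when
$v$ is replaced by $v^t$, since the two functions are equimeasurable on every
line. The contribution of the double integral does not decrease, by
Lemma~\ref{lem:slide} with $\kappa$ the indicator of
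$\{y^2<\varepsilon^2-|x'-z'|^2\}$. Hence $I_\varepsilon(v^t)\le I_\varepsilon(v)$.

For $V=\R^{d-1}$ this bounds $\varepsilon^{-d-p}I_\varepsilon(v^t)$, so
$v^t\in W^{1,p}(\R^d)$ by \cite{BBM01}. Difference quotients of a function
$g\in W^{1,p}$ converge in $L^p$. So $\varepsilon^{-d-p}I_\varepsilon(g)$ tends
to a fixed positive multiple of $\int_{\{x'\in V\}}|\nabla g|^p$. This proves
the inequality on $(c_1,c_2)\times V$. Neither measure charges a set
$\{c=\text{const}\}$, so the inequality extends to all Borel sets. By
\eqref{eq:speed} and \eqref{eq:frozen}, $u^t$ locally takes values in a compact
subset of $(0,\infty)$, which gives the first assertion.
\end{proof}

Let $\Omega$ be an open box whose closure is a compact subset of $\mathcal R$.
On $\overline\Omega$ write
\[
 A(c,x')=\bigcup_i(\zeta_i-\ell_i,\ \zeta_i+\ell_i)
\]
with finitely many $C^1$ functions $\zeta_i,\ell_i$. Their gradients are taken
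in $(c,x')$. The first components of $\nabla\ell_i\pm\nabla\zeta_i$ are
negative. Put
\[
 \Lambda(\sigma,\eta)=(1+|\eta|^2)^{p/2}|\sigma|^{1-p}
 \qquad(\sigma<0,\ \eta\in\R^{d-1}).
\]
This function is strictly convex. Indeed $\sqrt{1+|\eta|^2}$ is strictly convex,
and $a^pb^{1-p}$ is jointly convex, strictly increasing in $a$, and strictly
convex in $b$.

For small $t$ there is no merger over $\overline\Omega$. Up to a null set,
$\{(u^t,x')\in\Omega\}$ is then the disjoint union of the regions swept out by
the endpoints $y=\Phi_t(\zeta_i)\pm\ell_i$, and $u^t=c$ at these endpoints. They
remain strictly monotone in $c$, because $0<\Phi_t'\le1$. Changing variables
from $y$ to $c$ gives
\[
 \mathcal E^t(\Omega)=\sum_i\sum_\pm\int_\Omega
 \Lambda\bigl(\nabla\ell_i\pm\Phi_t'(\zeta_i)\nabla\zeta_i\bigr)\,dc\,dx' .
\]
Since $\Phi_t'=1-t\varphi'+o(t)$ locally uniformly,
\begin{equation}\label{eq:gain}
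 \mathcal E^t(\Omega)-\mathcal E^0(\Omega)=-t\,\mathcal D(\Omega)+o(t),
\end{equation}
where
\[
 \mathcal D(\Omega)=\sum_i\int_\Omega\varphi'(\zeta_i)
 \bigl[D\Lambda(\nabla\ell_i+\nabla\zeta_i)-D\Lambda(\nabla\ell_i-\nabla\zeta_i)\bigr]
 \cdot\nabla\zeta_i\,dc\,dx'.
\]
Each integrand is continuous and nonnegative. It is positive wherever
$|\zeta_i|>\delta$ and $\nabla\zeta_i\ne0$.

\begin{proposition}\label{prop:zero}
For every such box, $\nabla\zeta_i=0$ in $\Omega$ for all $i$.
\end{proposition}

\begin{proof}
\emph{A cutoff level.}
Since $r^{\beta/2}M(r)\to0$ at infinity, there are arbitrarily large $R$ with
$M(r)\le(R/r)^{\beta/2}M(R)$ for all $r\ge R$. Fix such an $R$ and put
$\varepsilon=M(R)\le CR^{-\beta}$. Take $R$ so large that $\varepsilon$ is
smaller than $c_*$ and than all levels in $\Omega$. By \eqref{eq:decay},
estimate \eqref{eq:harnack} holds for $r\ge2$. Also $u\ge\varepsilon$ in $B_R$.
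Hence
\begin{equation}\label{eq:band}
 R\le|x|\le CR,\qquad|\nabla u|\le C\varepsilon/R
 \qquad\text{on }\{\varepsilon/2<u<\varepsilon\},
\end{equation}
with $C$ independent of $R$.

Let $\chi$ be smooth, equal to $0$ on $[0,\varepsilon/2]$ and to $1$ on
$[\varepsilon,\infty)$, with $0\le\chi'\le4/\varepsilon$. Define $T$ by $T(0)=0$
and $T'=\chi^{1/(p-1)}$. Put $v=T(u)$ and $v^t=T(u^t)$. In the weak sense in
$\Rp$,
\begin{equation}\label{eq:v}
 -\Delta_pv=\chi(u)f(|x|,u)-\chi'(u)|\nabla u|^p .
\end{equation}

\emph{The first variation.}
For $t\le1$, the functions $v^t-v$ belong to $W^{1,p}$. By \eqref{eq:speed} and
\eqref{eq:frozen} they are supported in a fixed compact subset of $\Rp$.
Lemma~\ref{lem:ps}, convexity of $|\cdot|^p$, and \eqref{eq:v} give
\begin{equation}\label{eq:test}
\begin{aligned}
 \frac1p\bigl(\mathcal E^t(\Omega)-\mathcal E^0(\Omega)\bigr)
 &\ge\frac1p\int\bigl(|\nabla v^t|^p-|\nabla v|^p\bigr)\\
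 &\ge\int\chi(u)f(|x|,u)(v^t-v)-\int\chi'(u)|\nabla u|^p(v^t-v).
\end{aligned}
\end{equation}
By \eqref{eq:speed}, $|u^t-u|\le t|\nabla u|+o(t)$ uniformly on compact subsets
of $\Rp$. Let $F(r,c)=\int_0^c\chi(\tau)T'(\tau)f(r,\tau)\,d\tau$. By uniform
continuity, the first integral in the last line of \eqref{eq:test} differs by
$o(t)$ from
\[
 \int\bigl(F(|x|,u^t)-F(|x|,u)\bigr)\,dx
 =\iint\chi(c)T'(c)\Bigl(\int_{S_tA(c,x')}-\int_{A(c,x')}\Bigr)f(|x|,c)\,dy\,dc\,dx'.
\]
This is nonnegative by Lemma~\ref{lem:slide}. By \eqref{eq:band}, the second
integral is at most
\[
 t\int\chi'(u)|\nabla u|^{p+1}+o(t)\le Ct\,\varepsilon^pR^{d-1-p}+o(t).
\]
Divide \eqref{eq:test} by $t$, use \eqref{eq:gain}, and let $t\downarrow0$. We
obtain
\[
 \mathcal D(\Omega)\le CR^{d-1-p(\beta+1)} .
\]
Letting $R\to\infty$ gives $\mathcal D(\Omega)=0$. So $\nabla\zeta_i=0$ wherever
$|\zeta_i|>\delta$. The functions $\zeta_i$ do not depend on $\delta$, which is
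arbitrary. Hence $\nabla(\zeta_i^2)=0$, and $\zeta_i$ is constant in $\Omega$.
\end{proof}

\subsection{From local to radial symmetry}

Proposition~\ref{prop:zero} gives local symmetry in the sense of Brock. The
next step adapts his description of locally symmetric functions \cite{B00}.

\begin{lemma}\label{lem:ball}
Let $x\ne0$, $\nabla u(x)\ne0$, and $c=u(x)$. The component of $\{u>c\}$ that
has $x$ on its boundary is a ball, and $|\nabla u|$ is constant on the boundary
of this ball.
\end{lemma}

\begin{proof}
Let $n=\nabla u(x)/|\nabla u(x)|$. For a unit vector $e$ with $e\cdot n>0$, let
$\rho(e)$ be the first positive number with $u(x+\rho(e)e)=c$. We claim that
\begin{equation}\label{eq:reflect}
 \nabla u(x+\rho(e)e)=\nabla u(x)-2\bigl(e\cdot\nabla u(x)\bigr)e .
\end{equation}
Use $e$ as the $y$-direction. An endpoint $y(c,x')$ of a component of $A(c,x')$
has gradient $(1,-\nabla_{x'}u)/\partial_yu$. By Proposition~\ref{prop:zero}, at
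a regular level these gradients at the two ends of a component are opposite.
That is, $\partial_yu$ changes sign and $\nabla_{x'}u$ is the same. Now take
regular values $c_j\downarrow c$ on the line through $x$. The component of
$\{u>c_j\}$ on this line that contains $x+\rho(e)e/2$ has endpoints tending to
$x$ and $x+\rho(e)e$. This proves \eqref{eq:reflect}.

Both ends of the segment are therefore transversal crossings, and $\rho$ is
$C^1$ on the open hemisphere. Differentiate $u(x+\rho(e)e)=c$ and use
\eqref{eq:reflect}. This gives $(n\cdot e)\,d\rho=\rho\,d(n\cdot e)$, so
$\rho(e)=2R\,n\cdot e$ for a constant $R$. The open segments fill the ball with
center $x+Rn$ and radius $R$. Inside it $u>c$. On its boundary $u=c$ and
$|\nabla u|=|\nabla u(x)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
For $c>0$ let $D_c$ be the component of $\{u>c\}$ containing the origin. Let
$B_r$ be the largest centered ball in $D_c$. For small $\varepsilon>0$,
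comparison on $B_r\setminus B_{r/2}$ gives
$u\ge c+\varepsilon(|x|^{-\gamma}-r^{-\gamma})$. So $\nabla u\ne0$ at a point of
$\partial B_r\cap\partial D_c$. By Lemma~\ref{lem:ball}, $D_c$ is a ball, with
center $z(c)$ and radius $R(c)$, and $|\nabla u|=g(c)>0$ on its boundary.

Near $\partial D_c$ we have $u=c-g(c)\tau+o(|\tau|)$ uniformly, where
$\tau=|x-z(c)|-R(c)$. Hence, as $c_1\to c$, the sphere $\partial D_{c_1}$ lies
within $o(|c_1-c|)$ of the sphere with center $z(c)$ and radius
$R(c)-(c_1-c)/g(c)$. So $R$ is continuous and $z'(c)=0$. The balls $D_c$ shrink
to the origin as $c\to\infty$ and exhaust $\R^d$ as $c\to0$. Thus $z\equiv0$, and
every centered sphere is some $\partial D_c$. Therefore $u$ is radial and $u'<0$.
\end{proof}

\section{Two-sided bounds at a nonremovable singularity}\label{sec:bounds}

From now on $\beta$ is given by \eqref{eq:exponents}.

\begin{proposition}\label{prop:bounds}
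Assume \eqref{eq:range}, and let $u$ solve \eqref{eq:main} in
$B_1\setminus\{0\}$. Either the singularity is removable, or
\begin{equation}\label{eq:twosided}
 C^{-1}\le|x|^\beta u(x)\le C\qquad\text{near the origin.}
\end{equation}
\end{proposition}

\subsection{Removability and the subcritical case}

The first lemma is the argument of Pol\'a\v cik, Quittner, and Souplet
\cite{PQS07}.

\begin{lemma}\label{lem:upper}
Let $p<q<p^*$ and $\lambda\ge0$. A solution of \eqref{eq:hardy} in
$\{r/2<|x|<2r\}$ satisfies $N(r)\le Cr^{-\beta}$, with $C=C(d,p,q,s,\lambda)$.
\end{lemma}

\begin{proof}
By scaling take $r=1$. Suppose that solutions $u_j$ have unbounded maxima on
the unit sphere. The doubling lemma \cite[Lemma~5.1]{PQS07} gives, along a
subsequence, points $x_j$ with $\rho_j:=u_j(x_j)^{-(q-p)/p}\to0$ and the
following property. The ball of radius $j\rho_j$ about $x_j$ lies in the
annulus, and $u_j\le2^{p/(q-p)}u_j(x_j)$ on it. A subsequence of
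$u_j(x_j+\rho_jx)/u_j(x_j)$ converges to a positive entire solution of
$-\Delta_pU=cU^{q-1}$ with $c>0$. This contradicts (A).
\end{proof}

\begin{lemma}\label{lem:remove}
Assume \eqref{eq:range}. There is $\eta>0$, depending only on the parameters,
such that the singularity of a solution is removable if $|x|^\beta u\le\eta$
near the origin.
\end{lemma}

\begin{proof}
By scaling, assume the bound for $0<|x|\le1$. Suppose $-\Delta_pu\le g(|x|)$,
where $g\ge0$ is continuous and $g(|x|)$ is integrable in $B_1$. Then
\begin{equation}\label{eq:wolff}
 N(r)\le\eta+\int_r^1\Bigl(\rho^{1-d}\int_0^\rho\tau^{d-1}g(\tau)\,d\tau\Bigr)^{1/(p-1)}d\rho .
\end{equation}
To see this, add a constant $\varepsilon>0$ to the inner integral. The right side
becomes a radial solution of $-\Delta_pv=g$ that is comparable to $r^{-\gamma}$
near the origin. It exceeds $u$ there, since $\beta<\gamma$. Apply the comparison
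principle and let $\varepsilon\downarrow0$.

Fix $0<\sigma<(p-s)/(q-1)$, so that $\sigma<\beta<\gamma$. Suppose
$N(r)\le Ar^{-\beta}+2\eta r^{-\sigma}$ on $(0,1]$. This is true for $A=\eta$.
Use \eqref{eq:wolff} with
$g=\eta^{q-p}r^{-p}(Ar^{-\beta}+2\eta r^{-\sigma})^{p-1}$. It gives
\[
 N(r)\le\eta+C\eta^{(q-p)/(p-1)}\bigl(Ar^{-\beta}+2\eta r^{-\sigma}\bigr).
\]
Choose $\eta$ so that $C\eta^{(q-p)/(p-1)}\le1/2$. Then the assumed bound holds
with $A/2$ in place of $A$. Iterating, $N(r)\le2\eta r^{-\sigma}$. Since
$s+\sigma(q-1)<p$, estimate \eqref{eq:wolff} with $g=Cr^{-s-\sigma(q-1)}$ shows
that $u$ is bounded.

By \eqref{eq:harnack}, $|\nabla u|\le C/|x|$. Thus $u\in W^{1,p}(B_{1/2})$, and
the flux through $\partial B_r$ is $O(r^{d-p})$. So $u$ is a weak solution across
the origin. The right side of \eqref{eq:main} lies in $L^k$ for some $k>d/p$,
and $u$ is continuous by \cite{S64}.
\end{proof}

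\begin{proof}[Proof of Proposition~\ref{prop:bounds} for $q<q_c$]
Lemma~\ref{lem:upper} gives the upper bound. By \eqref{eq:harnack},
$r^\beta N(r)\le C_0m(r)$ for small $r$. Suppose the singularity is not removable.
By Lemma~\ref{lem:remove}, $\limsup_{r\to0}m(r)>\eta_1:=\eta/(2C_0)$.

Suppose also that $m(\rho_j)\to0$ for some $\rho_j\to0$. Let $r_j$ be the first
radius above $\rho_j$ with $m(r_j)=\eta_1$. Then $r_j\to0$. Since $M$ is
nonincreasing, $m(\rho_j)\ge(\rho_j/r_j)^\beta\eta_1$, so $\rho_j/r_j\to0$. A
subsequence of $u_{r_j}$ converges to a solution $U$ in $\Rp$. It satisfies
$|x|^\beta U\le C$ everywhere and $|x|^\beta U\le\eta$ in $B_1$. By
Lemma~\ref{lem:remove}, $U$ is bounded near the origin. By \eqref{eq:harnack},
\[
 |P(U;0,r)|\le Cr^{d-p}\max_{|x|=r}U^p .
\]
This tends to zero as $r\to0$, and also as $r\to\infty$ because $\beta>a_c$. That
contradicts \eqref{eq:poh}.
\end{proof}

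\subsection{Rigidity of $p$-harmonic limits}

\begin{lemma}\label{lem:mass}
Let $Z\subset\R^d$ be closed and countable, and let $G$ be positive and
$p$-harmonic in $\R^d\setminus Z$. Suppose that $G$ is unbounded near an isolated
point $z$ of $Z$, and that $P_0(G;z,r)=0$ for small $r$. Then
$G=B|x-z|^{-\gamma}$ for some $B>0$.
\end{lemma}

\begin{proof}
Take $z=0$. By (C), $h:=G-\Gamma$ is bounded near $0$, where
$\Gamma=B|x|^{-\gamma}$ and $B>0$. The functions $r^\gamma G(rx)$ converge to
$\Gamma$ in $C^1_{\rm loc}(\Rp)$ as $r\to0$. So $|\nabla h|=o(|\nabla\Gamma|)$ at
the origin.

The set $Z$ has zero $p$-capacity, so $G$ extends to a $p$-superharmonic function
in $\R^d$ \cite[Chapter~7]{HKM93}. For $0<\tau<1$ and $\varepsilon>0$, the
function $\tau\Gamma-\varepsilon$ lies below $G$ near $0$ and near infinity. The
comparison principle gives $h\ge0$. In $\R^d\setminus Z$ we have
\[
 \dv(\mathbf a\nabla h)=0,\qquad
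 \mathbf a=\int_0^1D^2L(\nabla\Gamma+\tau\nabla h)\,d\tau,\qquad L=\tfrac1p|\cdot|^p .
\]
The eigenvalues of $\mathbf a$ are comparable to
$(|\nabla\Gamma|+|\nabla G|)^{p-2}$, and $\nabla\Gamma\ne0$. So this linear equation
is locally uniformly elliptic. Since $\R^d\setminus Z$ is connected, either
$h\equiv0$ or $h>0$.

Suppose $h>0$, and let $\kappa(r)=\min_{|x|=r}h$ for small $r$. Comparison of $G$
with $\tau\Gamma+\kappa(r)$ gives $h\ge\kappa(r)$ in $B_r\setminus\{0\}$. Thus
$\kappa(r)$ increases to some $A\in(0,\infty)$ as $r\downarrow0$. The Harnack
inequality for $h-\kappa(4r)$ in $\{r/4<|x|<4r\}$ shows that $h(x)\to A$ as
$x\to0$. The Caccioppoli inequality for $h-A$ then shows that the mean of
$r|\nabla h|$ over $\{r<|x|<2r\}$ tends to zero.

The integrands of $P_0(G;0,r)$ and $P_0(\Gamma+A;0,r)$ differ by at most
$Cr^{1-d}(r|\nabla h|+|h-A|)$. Average over radii in $(r,2r)$ and let $r\to0$. We
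obtain
\[
 0=P_0(\Gamma+A;0,1)=-a_c|\mathbb S^{d-1}|\,A\,(B\gamma)^{p-1}<0,
\]
a contradiction.
\end{proof}

\subsection{Concentration at the Sobolev exponent}

In this subsection $s=0$ and $q=p^*$, so $\beta=a_c$.

\begin{lemma}\label{lem:visible}
Let $u_j$ be solutions in $B_{2\rho}$ with $u_j(0)=\max u_j\to\infty$ and
$|x|^\beta u_j\le K$. Along a subsequence there are $\varepsilon_j\to0$ such that
$u_j/\varepsilon_j$ converges in $C^1_{\rm loc}(B_{2\rho}\setminus\{0\})$ to a
$p$-harmonic function that is unbounded near $0$.
\end{lemma}

\begin{proof}
Let $\rho_j=u_j(0)^{-1/\beta}$ and $m_j(r)=r^\beta\min_{|x|=r}u_j$. By (B), a
subsequence of $(u_j)_{\rho_j}$ converges to a dilate of $U_\star$. So
$m_j(\rho_jr)$ converges locally uniformly on $(0,\infty)$ to a positive function
that vanishes at infinity. Let $r_j$ minimize $m_j$ on $[\rho_j,\rho]$. Then
$\varepsilon_j:=m_j(r_j)\to0$ and $r_j/\rho_j\to\infty$.

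Suppose $r_j\to0$ along a subsequence. Then a further subsequence of
$(u_j)_{r_j}/\varepsilon_j$ converges to a $p$-harmonic function $G$ in $\Rp$,
and $G\ge|x|^{-\beta}$ by the choice of $r_j$. By \eqref{eq:pohlimit},
$P_0(G;0,r)=0$. Lemma~\ref{lem:mass} gives $G=B|x|^{-\gamma}$. This is impossible
at infinity, since $\gamma>\beta$.

Hence $r_j$ stays away from zero. By the Harnack inequality, a subsequence of
$u_j/\varepsilon_j$ converges in the punctured ball. Its limit is at least
$|x|^{-\beta}$ in $B_\rho\setminus\{0\}$.
\end{proof}

Fix $K>2^\beta\sup|x|^\beta U_\star$, and consider the condition
\begin{equation}\label{eq:twopoint}
 |x-x_1|^\beta\min\{u(x),u(x_1)\}<K .
\end{equation}
It is invariant under translations and under $u\mapsto u_r$. For $u=U_\star$ it
holds for all pairs, because one of the two points has norm at least
$|x-x_1|/2$.

\begin{lemma}\label{lem:onepole}
Let $D=\R^d$ or $D=\Rp$, and let $u_j$ be solutions in open sets that exhaust
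$D$. Suppose each point of $D$ has a neighborhood in which \eqref{eq:twopoint}
holds for all pairs and all large $j$. Then a subsequence is locally bounded in
$D$, or there are $z\in D$ and $\varepsilon_j\to0$ such that, along a subsequence,
\[
 u_j/\varepsilon_j\to|x-z|^{-\gamma}\qquad\text{in }C^1_{\rm loc}(D\setminus\{z\}).
\]
\end{lemma}

\begin{proof}
Cover $D$ by a locally finite family of open balls $B^i$ whose closures lie in
such neighborhoods. Let $x_j^i$ be a maximum point of $u_j$ on $\overline{B^i}$.
By \eqref{eq:twopoint},
\begin{equation}\label{eq:isolated}
 u_j(x)\le K|x-x_j^i|^{-\beta}\qquad\text{on }\overline{B^i}.
\end{equation}
After a diagonal argument, $x_j^i\to x^i$ for each $i$, and $u_j(x_j^i)$ is either
bounded or tends to infinity. Let $Z$ be the set of points $x^i$ of the second
kind. It is locally finite in $D$, and $u_j$ is locally bounded in
$D\setminus Z$. We may assume $Z\ne\emptyset$.

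Let $z\in Z$, and choose a ball $B^i$ containing $z$. Then
$u_j(x_j^i)\to\infty$, and $x^i=z$ by \eqref{eq:isolated}. So
Lemma~\ref{lem:visible} applies in a small ball about $x_j^i$. The set
$D\setminus Z$ is connected. By the Harnack inequality, a subsequence of
$u_j/\varepsilon_j$, with $\varepsilon_j\to0$, converges there to a positive
$p$-harmonic function $G$. This function is unbounded near every point of $Z$.
By \eqref{eq:pohlimit}, $P_0(G;z,r)=0$ for small $r$. Lemma~\ref{lem:mass} gives
$G=B|x-z|^{-\gamma}$, and hence $Z=\{z\}$.
\end{proof}

\begin{lemma}\label{lem:twopoint}
There is $\rho>0$, depending only on $d$ and $p$, such that every solution in
$B_1$ satisfies \eqref{eq:twopoint} for all $x,x_1\in B_\rho$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $u_j$ that violate \eqref{eq:twopoint} at a pair of
points of $B_{1/j}$. For each $j$, the violating pairs in $\overline{B_{1/2}}$ form
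a compact set that avoids the diagonal. Choose such a pair to maximize
\[
 \frac{\min\{\frac12-|x|,\ \frac12-|x_1|\}}{|x-x_1|}.
\]
The maximum $R_j$ tends to infinity. Translate, rotate, and dilate so that the
chosen pair becomes $0,e$, where $e$ is a fixed unit vector. The new solutions
$v_j$ are defined in $B_{R_j}$ and satisfy $v_j(0),v_j(e)\ge K$. By maximality, the
points of any violating pair in $B_{R_j/2}$ are at distance at least $1/2$.

So Lemma~\ref{lem:onepole} applies with $D=\R^d$. In its first case, $v_j$
converges to an entire solution that violates \eqref{eq:twopoint}, contrary to
(B). In its second case, $v_j\to0$ at one of the points $0,e$. This is again a
contradiction.
\end{proof}

\subsection{The critical case}

Now let $q=q_c$ and $0\le s<p$.

\begin{lemma}\label{lem:alternative}
Let $u$ be a solution in $B_1\setminus\{0\}$ and $r_j\to0$, or a solution in $\Rp$
and $r_j\to\infty$. Along a subsequence, one of the following holds.
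\begin{enumerate}[(i)]
\item $u_{r_j}$ converges in $C^1_{\rm loc}(\Rp)$ to a solution.
\item $P(u)=0$, and there are $\varepsilon_j\to0$ such that $u_{r_j}/\varepsilon_j$
converges either to $1$ in $C^1_{\rm loc}(\Rp)$, or to $|x-z|^{-\gamma}$ in
$C^1_{\rm loc}(\R^d\setminus\{0,z\})$ for some $z\in\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $s>0$, then $q<p^*$, and the sequence is locally bounded by
Lemma~\ref{lem:upper}. If $s=0$, Lemma~\ref{lem:twopoint} allows us to apply
Lemma~\ref{lem:onepole} with $D=\Rp$. In either case, unless (i) holds, a
subsequence of $u_{r_j}$ tends to zero in $C^1$ near some centered sphere. Then
$P(u)=P(u_{r_j})\to0$, so $P(u)=0$.

It remains to consider a locally bounded sequence with
$u_{r_j}/\varepsilon_j\to G$ in $\Rp$. If $G$ is bounded near $0$, it is a positive
entire $p$-harmonic function by (C), hence constant. Otherwise
\eqref{eq:pohlimit} and Lemma~\ref{lem:mass} give $G=B|x|^{-\gamma}$.
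\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounds} for $q=q_c$]
In case (ii) of Lemma~\ref{lem:alternative} we have $m(r_j)\to0$. So if
$\liminf_{r\to0}m(r)>0$, every sequence $r_j\to0$ has a subsequence of type (i).
This gives \eqref{eq:twosided}.

Suppose $\liminf_{r\to0}m(r)=0$. Given $r_j\to0$, let $\rho_j$ minimize $m$ on
$[r_j,1/2]$. Then $m(\rho_j)\to0$ and $\rho_j\to0$. So a subsequence of
$u_{\rho_j}$ is of type (ii). Call its normalized limit $G$, and fix $T>1$ such
that $G$ has no pole in $\{|x|\ge T\}$. For fixed $x$ with $|x|\ge T$ and large $j$,
the choice of $\rho_j$ and the monotonicity of $M$ give
\[
 |x|^\beta u_{\rho_j}(x)\ge m(\rho_j|x|)\ge m(\rho_j)\ge\min_{\partial B_T}u_{\rho_j}.
\]
So $|x|^\beta G$ is bounded away from zero at infinity. Since $\gamma>\beta$, this
forces $G\equiv1$.

It follows that $m(\rho_j/2)/m(\rho_j)\to2^{-\beta}<1$. By minimality,
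$\rho_j/2<r_j\le\rho_j$ for large $j$. Hence $r_j^\beta N(r_j)\to0$ along the
subsequence. The sequence $r_j$ was arbitrary, so $|x|^\beta u(x)\to0$. By
Lemma~\ref{lem:remove} the singularity is removable.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Tangent solutions and decay of the nonradial part}\label{sec:tangent}

Let $u$ be as in Theorem~\ref{thm:local}. By Proposition~\ref{prop:bounds}, the
rescalings $u_r$ are precompact in $C^1_{\rm loc}(\Rp)$ as $r\to0$. Every limit
satisfies \eqref{eq:twosided} in all of $\Rp$. Since $p(\beta+1)\ge d$,
Theorem~\ref{thm:sym} shows that every limit is radial with negative derivative.
Thus Lemma~\ref{lem:ode} applies to every limit.

By compactness, $-\partial_ru$ is comparable to $r^{-\beta-1}$ near the origin. The
equation is therefore nondegenerate there, and Schauder estimates give
precompactness in $C^k_{\rm loc}$ for every $k$. Let $\bar u(r)$ be the mean of $u$
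on $\partial B_r$. Then
\[
 \Theta(r):=\sum_{i=0}^3r^{\beta+i}\max_{|x|=r}|\nabla^i(u-\bar u)|\to0
 \qquad(r\to0).
\]
Put $h=-\bar u'$ and $\mathcal N=-\Delta_p\bar u-r^{-s}\bar u^{q-1}$. Since $u$ solves
\eqref{eq:main},
\begin{equation}\label{eq:residual}
 |\mathcal N|+r|\mathcal N'|\le C\,\Theta(r)\,h^{p-1}/r .
\end{equation}

\begin{proposition}\label{prop:rate}
If $q=q_c$, then $\Theta(r)=O(r)$.
\end{proposition}

\begin{proof}
With $L=|\cdot|^p/p$, let
\[
 \mathcal L_v\psi=-\dv\bigl(D^2L(\nabla v)\nabla\psi\bigr)-(q-1)|x|^{-s}v^{q-2}\psi .
\]
Fix a unit vector $e$ and write $\theta_e=e\cdot x/|x|$. Let $\tilde u$ be the
reflection of $u$ across $e^\perp$. The odd function $W=u-\tilde u$ satisfies
\[
 \mathcal LW=0,\qquad\mathcal L:=\int_0^1\mathcal L_{\tau u+(1-\tau)\tilde u}\,d\tau,
 \qquad |W|\le Cr^{-\beta}|\theta_e| .
\]
Near the origin, $\mathcal L$ is uniformly elliptic with smooth coefficients after
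rescaling, and it commutes with the reflection. All constants below are
independent of $e$.

\emph{Barriers.}
Note that $h^p$ is comparable to $r^{-d}$. Let $k$ be one of the functions
\[
 k_0=r^{-3/2},\qquad k_1=r^{-1/2},\qquad k_2=1-r^{1/4},
\]
and for small $r$ define
\[
 g(r)=\int_0^r\frac{k(\rho)}{\rho^{d-1}h(\rho)^p}\,d\rho,\qquad\Psi_k=g\,h\,\theta_e .
\]
Then $g$ is comparable to $r^2k$, and $r|g'|+r^2|g''|\le Cg$. Where $\theta_e>0$,
the function $\Psi_k$ is comparable to $r^{1-\beta}k\,\theta_e$.

We have $h\theta_e=-\partial_e\bar u$. Differentiating the definition of $\mathcal N$
in the direction $e$ gives
$\mathcal L_{\bar u}(h\theta_e)=(sr^{-s-1}\bar u^{q-1}-\mathcal N')\theta_e$. By the
product rule,
\[
 \mathcal L_{\bar u}\Psi_k
 =\Bigl(-\frac{(p-1)k'}{r^{d-1}h}+g\bigl(sr^{-s-1}\bar u^{q-1}-\mathcal N'\bigr)\Bigr)\theta_e .
\]
The function $(\mathcal L-\mathcal L_{\bar u})\Psi_k$ is odd under the reflection, and
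its angular derivatives are $O(\Theta h^{p-1}k)$. So it is
$O(\Theta h^{p-1}k|\theta_e|)$. Together with \eqref{eq:residual}, this gives
\begin{equation}\label{eq:barrier}
 \mathcal L\Psi_k\ge\frac{\theta_e}{r^{d}h}\bigl(-(p-1)rk'-C\Theta k\bigr)
 \qquad\text{where }\theta_e>0 .
\end{equation}
Since $\Theta\to0$, the right side is positive for $k=k_0,k_1$ and small $r$.

\emph{Comparison.}
Suppose that $\mathcal L\Psi_k>0$ and $\mathcal L\Psi_{k_0}>0$ in the half-ball
$\{0<r<r_0,\ \theta_e>0\}$. Choose $C_1$ so that $W\le C_1\Psi_k$ on the part where
$r\ge r_0/2$. For $\varepsilon>0$ put $\Psi=C_1\Psi_k+\varepsilon\Psi_{k_0}$. The
quotient $W/\Psi$ extends continuously to the flat boundary, and it tends to zero
uniformly as $r\to0$. If its supremum $\sigma$ exceeds $1$, it is attained at a point
with $0<r<r_0/2$. The nonnegative strict supersolution $\sigma\Psi-W$ then vanishes
at an interior point, or has zero normal derivative at a point of the flat
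boundary. The strong maximum principle and the Hopf lemma exclude both cases.
Letting $\varepsilon\downarrow0$ gives $W\le C_1\Psi_k$.

The same argument applies to $-W$, so $|W|\le Cr^{1-\beta}k$. Schauder estimates give
$|\nabla^iW|\le Cr^{1-\beta-i}k$ for $i\le3$. Every orthogonal map $O$ is a product of
at most $d$ reflections, so $u-u\circ O$ obeys the same bounds. Averaging over $O$
gives $\Theta\le Crk$.

With $k=k_1$ we obtain $\Theta=O(r^{1/2})$. Since $-rk_2'=r^{1/4}/4$, the right side
of \eqref{eq:barrier} is now also positive for $k=k_2$ and small $r$. A second
application of the comparison gives $\Theta=O(r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
If $q<q_c$, every limit of $u_r$ equals $w_0|x|^{-\beta}$, by
Subsection~\ref{sec:tangent} and Lemma~\ref{lem:ode}. This proves (ii).

Let $q=q_c$. Every limit of $u_r$ is a Fowler solution with Pohozaev integral $P(u)$.
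Hence
\begin{equation}\label{eq:negative}
 E:=P(u)/|\mathbb S^{d-1}|\in[E_0,0).
\end{equation}
Let $X(t)=(w,\xi)$ be the phase-plane variables of $\bar u$. As $t\to-\infty$, the
curve $X$ approaches $\{H=E\}$. By \eqref{eq:residual} and
Proposition~\ref{prop:rate}, it solves \eqref{eq:ode} up to an error $O(e^t)$.
Therefore
\begin{equation}\label{eq:drift}
 \Bigl|\frac d{dt}H(X)\Bigr|\le Ce^t|\nabla H(X)| .
\end{equation}

Suppose $E=E_0$. Near $X_0$, both $|\nabla H|$ and $|X-X_0|$ are comparable to
$\sqrt{H-E_0}$. Integrating \eqref{eq:drift} from $-\infty$ gives $|X-X_0|=O(e^t)$.

Suppose $E>E_0$. Near the periodic orbit $\{H=E\}$ there are smooth coordinates
$(H,\phi)$, with $\phi\in\R/\mathbb Z$, in which \eqref{eq:ode} reads $\dot H=0$,
$\dot\phi=\omega(H)$. Along $X$, estimate \eqref{eq:drift} gives $H=E+O(e^t)$. Hence
$\dot\phi=\omega(E)+O(e^t)$, and $\phi=\omega(E)t+\phi_0+O(e^t)$ for some $\phi_0$.

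In both cases $\bar u=U(1+O(r))$ for a Fowler solution $U$.
Proposition~\ref{prop:rate} gives $u=\bar u\,(1+O(r))$, and (i) follows.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:global} and Corollary~\ref{cor:hardy}}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Proposition~\ref{prop:bounds}, $u\to\infty$ at the origin. If $q<q_c$,
Lemma~\ref{lem:upper} gives \eqref{eq:decay}, and Theorem~\ref{thm:sym} applies.

If $q=q_c$, then $P(u)<0$ by \eqref{eq:negative}. So case (ii) of
Lemma~\ref{lem:alternative} cannot occur along any sequence $r_j\to\infty$. Hence
\eqref{eq:twosided} holds in all of $\Rp$. Theorem~\ref{thm:sym} shows that $u$ is
radial and strictly decreasing. By Lemma~\ref{lem:ode} it is a Fowler solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hardy}]
Lemma~\ref{lem:upper} gives \eqref{eq:decay}, and $\beta\ge a_c$. In
$B_1\setminus\{0\}$ we have $u\ge M(1)$, so $-\Delta_pu\ge c|x|^{-p}$ with $c>0$. Let
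$\psi$ solve $-\Delta_p\psi=c|x|^{-p}$ in $\{1/2<|x|<2\}$ with zero boundary values.
It is radial and positive. For $r<1/2$, comparison gives
$u(x)\ge M(2r)+\psi(x/r)$ in $\{r/2<|x|<2r\}$. Thus $M(r)\ge M(2r)+\psi(1)$, and
$u\to\infty$ at the origin. Theorem~\ref{thm:sym} applies.
\end{proof}

\end{document}
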